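\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\hub}{\mathrm{hub}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}

\title{KKT Points of Nonconvex Quadratic Programs Stay Hard\\ under Random Perturbation of the Objective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Augmented Lagrangian and penalty methods reach an $\eps$-KKT point of a nonconvex constrained problem at a cost polynomial in $1/\eps$. Generic problems have nondegenerate solutions, so one may hope that a little noise in the objective lowers the cost to a polynomial in $\log(1/\eps)$. We show that this fails already for linearly-constrained quadratic programs. Add Gaussian noise of standard deviation $s$ to every linear and quadratic coefficient of the objective. If some algorithm then finds an $\eps$-KKT point in time polynomial in the input size, $1/s$ and $\log(1/\eps)$, every problem in the class UEOPL can be solved in randomized polynomial time in the worst case. This class contains the P-matrix linear complementarity problem, simple stochastic games, and problems that are hard under cryptographic assumptions. The reduction works for every small perturbation of the objective that is independent of the instance. Its main tool is a family of periodic features that converts additive noise of a fixed size into small relative errors at all scales at once.
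\end{abstract}

\section{INTRODUCTION}

Complexity bounds for nonconvex constrained optimization have improved steadily, but they remain powers of $1/\eps$. For example, the inexact augmented Lagrangian method (iALM) of Li, Chen, Liu, Lu and Xu \cite{li} needs $\tilde O(\eps^{-5/2})$ steps under affine constraints and $\tilde O(\eps^{-3})$ steps under nonconvex ones. That work aims to bring theory closer to observed performance. A basic question behind this aim is whether a power of $1/\eps$ is needed at all once the data contain some randomness.

We study the question for the first test problem of \cite{li}, the nonconvex linearly-constrained quadratic program (LCQP)
\begin{equation}\label{eq:qp}
\min_{u\in\RR^n}\Big\{\tfrac12u^\top Qu+q^\top u,\ \text{ s.t. } Au=b,\ u\in\cB\Big\},
\end{equation}
where $Q$ is symmetric and $\cB$ is a box. We use smoothed analysis \cite{st}: an adversary chooses an instance, noise is added to $Q$ and $q$, and the algorithm must solve the perturbed instance. A negative answer for \eqref{eq:qp} carries over to every problem class that contains it.

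\subsection{Related works}

For \eqref{eq:qp}, Ye \cite{ye} gives a fully polynomial-time approximation scheme (FPTAS) for KKT points. For nonlinear constraints under a regularity condition, Zuo, Lin, Liu and Xu \cite{zuo} recently reduced the number of first-order oracle calls to $O(\eps^{-2})$. In the worst case, computing a KKT point of a quadratic program is CLS-complete \cite{fghs}. That reduction depends on exponentially precise objective coefficients, so it says nothing about noisy instances.

Several results suggest that noise should help. Descent methods for quadratic programs converge linearly in the limit \cite{lt}. Generic perturbations of semialgebraic problems give nondegeneracy and strict complementarity \cite{dil}. Local max-cut, a discrete relative of \eqref{eq:qp}, is PLS-complete \cite{sy} but takes smoothed polynomial time when all pairwise weights are perturbed \cite{abpw}. For binary linear optimization over a fixed feasible set, a pseudopolynomial algorithm implies smoothed polynomial time under objective noise \cite{bv}. Cortild and Cartis \cite{cc} discuss smoothed complexity in continuous optimization.

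The closest negative result is the smoothed hardness of Nash equilibria by Chen, Deng and Teng \cite{cdt}. They show that a smoothed polynomial algorithm would give a randomized FPTAS, and then that an FPTAS is unlikely. This route is closed for \eqref{eq:qp}, which has an FPTAS. For linear systems, Derezi\'nski et al.\ \cite{dmmm} prove a matrix-vector lower bound that holds under all oblivious perturbations.

\subsection{Contributions}

We make three contributions. First, we prove that KKT points of \eqref{eq:qp} cannot be computed in smoothed polynomial time under objective noise, unless all of UEOPL can be solved in randomized polynomial time. The statement covers all algorithms, and we know of no earlier smoothed hardness result for this problem. Second, we prove that KKT points of a bilinear program remain hard when every gradient entry may have an inverse-polynomial \emph{relative} error. Third, we give a general reduction that turns hardness under relative errors into hardness under additive noise.

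\begin{remark}
Several ingredients come from earlier work. Gates with geometrically decreasing weights are standard in local search \cite{sy,fghs}, and hardness under relative tolerances was proved for congestion games in \cite{sv}. Our checkpoints resemble those of Bennett \cite{bennett}, and our random phases resemble random Fourier features \cite{rr}. The linear descriptions use the folding idea of \cite{btn,kp} and a factorization of the gap to a tangent line, as in \cite{sch}. We prove the versions that we need.
\end{remark}

\subsection{Comparison with existing complexity results}

Table~\ref{tab} places our result among the known ones. It is consistent with the upper bounds, because our tolerance $\eps$ is exponentially small.

\begin{table}[h]
\centering\small
\caption{Complexity of finding local solutions, with and without noise.}\label{tab}
\begin{tabular}{|c|c|c|c|}\hline
Reference & problem & perturbed data & result\\\hline\hline
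iALM \cite{li} & LCQP & none & $\tilde O(\eps^{-5/2})$ steps\\\hline
\cite{zuo} & nonlinear constraints & none & $O(\eps^{-2})$ oracle calls\\\hline
\cite{fghs} & box-constrained QP & none & CLS-complete\\\hline
\cite{abpw} & local max-cut & all weights & smoothed polynomial\\\hline
this paper & LCQP & all entries of $Q$ and $q$ & UEOPL-hard\\\hline
\end{tabular}
\end{table}

\subsection{Notations, definitions, and assumptions}

The symbol $\|\cdot\|$ denotes the Euclidean or spectral norm, and $\cN_X$ denotes the normal cone of $X$. The letter $C$ stands for absolute constants that may change between lines. The size of an instance is its bit length.

\begin{assumption}[normalization]\label{as}
Before perturbation, \eqref{eq:qp} is feasible and has rational data, with $\|Q\|\le1$, $\|q\|\le1$ and $\cB\subseteq[-1,1]^n$.
\end{assumption}

\begin{definition}[$\eps$-KKT point, as in \cite{li}]
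A point $u\in\cB$ is an $\eps$-KKT point of \eqref{eq:qp} if, for some multiplier $y$,
\[
\|Au-b\|\le\eps,\qquad \dist\big(0,\,Qu+q+A^\top y+\cN_\cB(u)\big)\le\eps .
\]
\end{definition}

\begin{definition}[smoothed polynomial time]\label{def:sm}
Replace $(Q,q)$ by $(Q+Q',q+q')$. Here $Q'$ is symmetric, and the entries of $q'$ and of the upper triangle of $Q'$ are independent $N(0,s^2)$ variables, readable to any precision. An algorithm runs in smoothed polynomial time if, for every instance satisfying Assumption~\ref{as} and all $s,\eps\in(0,1)$, it returns an $\eps$-KKT point of the perturbed instance within $\poly(\mathrm{size},1/s,\log(1/\eps))$ steps with probability at least $2/3$.
\end{definition}

By Markov's inequality, polynomial expected time is a special case.

\begin{definition}[the problem \textsc{Line}]
The input consists of Boolean circuits $S$ and $V$. The circuit $S$ maps bit strings of a fixed length, called labels, to labels, and $V$ maps labels to $\{0,\dots,2^d-1\}$. A label $\ell$ is a vertex if $S(\ell)\ne\ell$. The zero label is a vertex, and $V(0)=0$. The task is to find either
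\begin{enumerate}
\item[(i)] a vertex $\ell$ such that $S(\ell)$ is not a vertex or $V(S(\ell))\ne V(\ell)+1$, or
\item[(ii)] two distinct vertices with the same value of $V$.
\end{enumerate}
\end{definition}

This is the problem \textsc{UniqueForwardEOPL+1} of Fearnley, Gordon, Mehta and Savani \cite{fgms}. Their reductions show that it is complete for the class UEOPL (Unique End of Potential Line), a subclass of CLS. They also show that UEOPL contains the P-matrix linear complementarity problem, parity games and simple stochastic games. The class is hard under the obfuscation assumptions of \cite{hy}.

\section{A THREE-LAYER CONSTRUCTION OF HARD INSTANCES}

Fix an instance of \textsc{Line}. Below, ``polynomial'' refers to its size. The inner layer (Section~\ref{s:inner}) encodes the instance in a bilinear program whose variables live on widely separated scales. Each variable tolerates errors proportional to its own scale. The middle layer (Section~\ref{s:middle}) makes additive noise act like such errors. The outer layer (Section~\ref{s:outer}) expresses the result by linear constraints.

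\subsection{A bilinear program that tolerates relative errors}\label{s:inner}

Let $U(z)=\frac12z^\top Wz+f^\top z$, where $W$ is symmetric with zero diagonal, and let $Z\subseteq[-1,1]^N$ be a polytope. Positive weights $e_i$ are \emph{admissible} if $e_i\ge|f_i|+\sum_j|W_{ij}|$ for all $i$. We call $z\in Z$ a \emph{$\gamma$-equilibrium} if
\begin{equation}\label{eq:equil}
\nabla U(z)+\lambda\in\cN_Z(z)\quad\text{for some $\lambda$ with $|\lambda_i|\le\gamma e_i$ for all $i$.}
\end{equation}
For $\gamma=0$, these are the KKT points for maximizing $U$ over $Z$.

\begin{lemma}\label{lem:inner}
One can compute in polynomial time a function $U$, a nonempty polytope $Z$, admissible weights $e_i$, and an inverse-polynomial $\gamma\le1/4$ with the following property. From any point within $\ell_\infty$-distance $1/4$ of a $\gamma$-equilibrium, a solution of \textsc{Line} can be computed in polynomial time. The numbers $e_i$ and $\gamma$ are integer powers of $4$.
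\end{lemma}

The program contains a binary counter. Each digit that is switched on is backed by a stored vertex, and a circuit at the smallest scale computes the next vertex. This vertex is copied upward, one scale at a time, until it switches on another digit. Only neighboring scales need to push each other, which is why relative accuracy suffices. All proofs are in Appendix~\ref{app}.

\subsection{Periodic features}\label{s:middle}

Let $\omega$ be the even, $2$-periodic function with $\omega(\tau)=1-6\tau^2+4\tau^3$ on $[0,1]$. It is $C^2$ and satisfies
\[
|\omega|\le1,\qquad|\omega'|\le3,\qquad|\omega''|\le12,\qquad\omega(\tau+1)=-\omega(\tau).
\]
Let $\theta\le1/256$ be a sufficiently small absolute constant and let $m$ be a large integer, both powers of $4$. Set
\begin{equation}\label{eq:par}
\mu=\frac{\theta\gamma}{16},\qquad\beta=\frac1{Nm},\qquad h_i=\frac1\mu\sqrt{\frac{e_i}{\theta m}},\qquad\eta=\frac{\mu}{16}\min_i\sqrt{e_i}.
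\end{equation}
Multiplying $U$ and all $e_i$ by a common positive factor does not change the equilibria. We use the largest power of $4$ for which $h_i\le\mu\beta/10$ for all $i$. Then $\sum_ie_i\le\mu^4\beta/100$.

We replace each variable $z_i$ by a block $(x_{i1},\dots,x_{im})$ of new variables and define
\begin{equation}\label{eq:Y}
Y_i(x)=\frac1{\mu m}\sum_{l=1}^m\omega\Big(\frac{x_{il}}{h_i}+\phi_{il}\Big),\qquad x\in\RR^{Nm}.
\end{equation}
The phases $\phi_{il}$ are independent and uniform on $\{0,\frac12,1,\frac32\}$.

Noise in the objective may move $x$ by exponentially many periods. However, $Y_i$ is close to zero at any point that is independent of its phases, however far that point has moved. To make $Y_i$ large, a force must act along $\nabla Y_i$. The next lemma makes this precise.

\begin{lemma}\label{lem:middle}
Let $\cF$ be a finite set of quadratic functions $\Phi$ on $\RR^{Nm}$ with $\frac\mu2I\preceq\nabla^2\Phi\preceq2\mu I$, fixed before the phases are drawn. With probability at least
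\begin{equation}\label{eq:prob}
1-3N|\cF|(10N/\eta)^N\exp(-m\mu^2/8),
\end{equation}
the following holds for all $\Phi\in\cF$, all $x$, and all $\lambda$ with $|\lambda_i|\le4e_i$. If
$\|\nabla\Phi(x)+\sum_i\lambda_i\nabla Y_i(x)\|\le\eta$, then
\begin{equation}\label{eq:resp}
\sgn(\lambda_i)\,Y_i(x)\le1-\frac{2|\lambda_i|}{\gamma e_i}\qquad\text{for all }i.
\end{equation}
\end{lemma}

The lemma puts no bound on the linear term of $\Phi$. We will apply it with $|\cF|\le(30/\eta)^2$. Since $\log(1/\eta)$ is at most a polynomial plus $O(\log m)$, we can fix a polynomially bounded $m$ that makes \eqref{eq:prob} at least $1-2^{-N}$.

\subsection{A small linear description}\label{s:outer}

Let $\hub(y)=\frac12y^2-\frac12(|y|-1)_+^2$. Its derivative is the projection of $y$ onto $[-1,1]$. Define
\begin{align}
\Gamma(y)&=\min_{z\in Z}\Big\{\tfrac12\sum_ie_iz_i^2-U(z)+3\sum_ie_i|y_i-z_i|\Big\},\label{eq:Gamma}\\
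H(x)&=\tfrac12\|x\|^2+\Gamma(Y(x))-\sum_ie_i\,\hub(Y_i(x)).\label{eq:H}
\end{align}
By admissibility, $\mathrm{diag}(e)-W$ is diagonally dominant, so $\Gamma$ is convex. On $\cX=[-\beta,\beta]^{Nm}$ we have $\|x\|^2\le\beta$ and $|H|\le\beta/2+9\sum_ie_i/\mu\le1/2$.

A \emph{$\delta$-description} of a function $F$ on a polytope $X$ consists of a rational polytope $\Pi$ in variables $(x,v)$ and an affine function $a$ such that
\[
F(x)-\delta\le\min\{a(x,v):(x,v)\in\Pi\}\le F(x)\qquad\text{for all }x\in X .
\]
We require that $\Pi$ projects onto $X$ and has explicit bounds on all variables.

\begin{lemma}\label{lem:outer}
For any phases, a $\delta$-description of $H$ on $\cX$ can be computed in time polynomial in the input size and $\log(1/\delta)$. Its numbers of variables and constraints do not depend on the phases.
\end{lemma}

\section{COMPLEXITY RESULTS}

\subsection{The hard quadratic program}

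Let $\delta=c_0(\eta\beta)^2$ for a small absolute constant $c_0$, and take $(\Pi,a)$ from Lemma~\ref{lem:outer}. Our instance is
\begin{equation}\label{eq:hard}
\min_{x,t,v}\Big\{t-\tfrac{1-\mu}2\|x\|^2,\ \text{ s.t. }(x,v)\in\Pi,\ \ t\ge a(x,v),\ \ x\in\cX,\ \ |t|\le1\Big\}.
\end{equation}
To put it in the form \eqref{eq:qp}, add bounded slack variables to $v$. Then rescale $v$ so that $\|v\|\le\delta$ on the whole box. Assumption~\ref{as} holds, and $\|u\|\le2$ for all $u=(x,t,v)\in\cB$. By Lemma~\ref{lem:outer},
\begin{equation}\label{eq:epi}
\begin{gathered}
\text{every feasible point has }t\ge H(x)-\delta,\\
\text{and every $x\in\cX$ extends to a feasible point with }t=H(x).
\end{gathered}
\end{equation}

We use Hoffman's bound in the form of \cite[Theorem~10.5]{schrijver}. If the sets $\{u\in\cB:Au=b\}$ and $\{u\in\cB:Au=b'\}$ are nonempty, then their Hausdorff distance is at most $\kappa\|b-b'\|$. Here $\kappa\ge1$ is an explicit number with polynomially many bits. Set
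\[
\eps=\delta/\kappa,\qquad\sigma=\mu\beta/100 .
\]
Both $\log(1/\eps)$ and $1/\sigma$ are polynomially bounded.

\subsection{Main theorems}

\begin{theorem}[reduction that survives perturbation]\label{thm:red}
Fix any symmetric $Q'$ and any $q'$ with $\|Q'\|\le\sigma$ and $\|q'\|\le\sigma$, and add $\frac12u^\top Q'u+q'^\top u$ to the objective of \eqref{eq:hard}. With probability at least $1-2^{-N}$ over the phases, every $\eps$-KKT point of the perturbed problem yields a solution of \textsc{Line} in polynomial time.
\end{theorem}

By conditioning, the same holds for a random perturbation of this size with any distribution that is independent of the phases. The Gaussian case gives our main result.

\begin{theorem}[smoothed hardness of LCQP]\label{thm:main}
If KKT points of \eqref{eq:qp} can be computed in smoothed polynomial time, then every problem in UEOPL has a randomized algorithm with polynomial worst-case running time. This holds even if the algorithm is only required to work when the unperturbed $Q$ is diagonal and negative semidefinite.
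\end{theorem}

\begin{remark}[independence is needed]
In $O(\sigma^{-2})$ steps, the projected gradient method finds a feasible point of \eqref{eq:hard} with stationarity residual at most $\sigma$. This is an exact KKT point for \emph{some} $q'$ of norm at most $\sigma$. So solving a nearby instance of one's own choice is easy, while solving a random nearby instance is UEOPL-hard.
\end{remark}

\begin{remark}[scope]\label{rem:scope}
The constraints are not perturbed, and they contain coefficients of exponentially different sizes. The regularity condition of \cite{li} holds by Claim~1 there, but its constant may be exponentially small. Rescaling suppresses the noise only on $v$, which does not appear in the objective of \eqref{eq:hard}. It cannot protect the variables that carry the nonconvexity, since shrinking a variable shrinks its quadratic terms faster than the linear noise. Those variables receive the full noise, and Lemma~\ref{lem:middle} is what controls it.
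\end{remark}

\section{CONCLUSION}

We have shown that random perturbation of the objective does not lead to a $\poly\log(1/\eps)$ algorithm for KKT points of nonconvex quadratic programs, unless UEOPL is easy. A polynomial guarantee of that kind, for iALM or any other method, therefore needs more than a noisy objective. Our argument does not cover perturbed constraints or pure box constraints, and it does not give hardness for the larger class CLS.

\appendix
\section{PROOFS}\label{app}

\subsection{Proof of Lemma~\ref{lem:inner}}

Symbols introduced in this proof are local to it. We write $+1$ for true and $-1$ for false. For $c=(c_0,\dots,c_{d-1})\in\{\pm1\}^d$, let $\#c=\sum_{j:\,c_j=1}2^j$.

\paragraph{Certificates.}
Fix a circuit that, given $(c,\ell)$, tests whether $\ell$ is a vertex with $V(\ell)=\#c+1$. A string $(c,a)\in\{\pm1\}^k$ is a \emph{certificate} if its \emph{data part} $a$ consists of a label that passes this test, followed by the wire values of the test. Two facts follow from the definition. No certificate has $\#c=2^d-1$. Also, the labels of two different certificates with the same $c$ form a solution of type (ii).

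The certificates are the satisfying assignments of a CNF formula with three literals per clause, allowing repetitions. Let $P$ be the set of $w\in[-1,1]^k$ for which the literals of every clause sum to at least $-1$. Then $P$ contains $0$ and all certificates.

\paragraph{Variables.}
There is a counter $c\in[-1,1]^d$. There are \emph{registers} $L_j$ for $0\le j<d$ and $R_j$ for $-p\le j<d$, where $p$ is fixed below. We call $j$ the level of $L_j$, $R_j$ and $c_j$. A register $r$ has variables
\[
a_r\in[-1,1]^{k-d},\qquad s_r\in[0,1],\qquad w_r\in s_rP .
\]
These constraints are linear. For $r$ at level $j$, define $c^r$ by $c^r_i=c_i$ for $i>j$ and $c^r_i=1$ for $i\le j$, with the one exception that $c^{L_j}_j=-1$. In particular, $c^r=c$ at negative levels.

There is also an \emph{update circuit} made of NAND gates. It takes the least $j$ with $c_j=1$ and selects the label $\ell$ in $a_{L_j}$. If there is no such $j$, it selects $\ell=0$. It outputs $S(\ell)$ followed by the wire values of the test on $(c,S(\ell))$, using distinct output gates. We build it so that entries of $a_{L_j}$ are read only by gates whose other input is $c_j$. Pad it to $2p-1$ gates, listed in topological order. Gate $i$ has a variable $g_i\in[-1,1]$, and $g_i',g_i''$ denote the variables of its inputs.

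The polytope $Z$ is the product of all these domains.

\paragraph{Objective.}
Let $M$ be the least power of $4$ with $M\ge100k$. Let $o_j$ be the data part of $w_{R_j}$, and let $o_{-p-1}$ be the vector of output gate variables. Writing $j$ for the level of $r$ in the first sum, define
\begin{align*}
U={}&\sum_r\Big[M^{2j}\Big(\langle w_r,(c^r,a_r)\rangle-(k-\tfrac14)s_r\Big)+M^{2j-3}\langle o_{j-1},a_r\rangle\Big]\\
&+\sum_{j=0}^{d-1}M^{2j-1}c_j(2s_{L_j}-1)+\sum_{i=1}^{2p-1}M^{-3-i}g_i(1-g_i'-g_i'').
\end{align*}
Give weight $M^{2j+1}$ to every variable at level $j$, and weight $M^{-2-i}$ to $g_i$. Summing the coefficients of each variable shows that these weights are admissible. Put $\gamma=M^{-5}$.

\paragraph{Forces.}
Fix a $\gamma$-equilibrium, and call the entries of $\nabla U+\lambda$ in \eqref{eq:equil} \emph{forces}. Since $Z$ is a product, any entry of $a_r$, $c$ or $g$ with a nonzero force equals the sign of that force.

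We bound the minor terms in each force. The error $\lambda$ is at most $M^{2j-4}$ at level $j$ and $M^{-7-i}$ at gate $i$. The gate terms contribute at most $2\sum_{i\ge1}M^{-3-i}\le3M^{-4}$ to the force on a circuit input, and all inputs have level $j\ge0$. The variable $c_j$ occurs in $c^r$ only for registers below level $j$, and these contribute at most $3M^{2j-2}$. Later gates and the register $R_{-p}$ contribute at most $4M^{-4-i}$ to the force on $g_i$. Therefore, with $\pm$ denoting an entrywise error bound, the forces are
\begin{align}
\text{on }a_r:&\quad M^{2j}\cdot(\text{data part of }w_r)+M^{2j-3}o_{j-1}\pm4M^{2j-4},\label{f:a}\\
\text{on }c_j:&\quad M^{2j-1}(2s_{L_j}-1)\pm4M^{2j-2},\label{f:c}\\
\text{on }g_i:&\quad M^{-3-i}(1-g_i'-g_i'')\pm5M^{-4-i}.\label{f:g}
\end{align}
Similarly, over $0\le s\le1$ and $w\in sP$, the pair $(s_r,w_r)$ maximizes a homogeneous linear function
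\[
\langle w,(c^r,a_r)\rangle-(k-\tfrac14)s+E(s,w),\qquad
|E(s,w)|\le\Big(\frac{2k+2}M+\frac{k+1}{M^4}\Big)s\le\frac s{20}.
\]
This has two consequences.

\begin{enumerate}
\item[(R1)] \emph{If $(c^r,a_r)$ is a certificate, then $s_r=1$.}

Indeed, the choice $s=1$, $w=(c^r,a_r)$ has positive value, and a positive maximum of a homogeneous function is attained only at $s=1$.

\item[(R2)] \emph{If $s_r>0$, then $w_r/s_r$ and $(c^r,a_r)$ have the same sign vector, all their entries have absolute value at least $\frac12$, and that sign vector is a certificate.}

Indeed, the maximum is nonnegative, so $\langle w_r/s_r,(c^r,a_r)\rangle\ge k-\frac12$. Each of the $k$ products is at most $1$, so each is at least $\frac12$. A clause violated by the sign vector would have literal sum at most $-\frac32$ at $w_r/s_r$, which lies in $P$.
\end{enumerate}

\paragraph{The counter is Boolean.}
We show by downward induction on $j$ that one of the following holds:
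\begin{equation}\label{eq:dich}
\begin{aligned}
&s_{L_j}<\tfrac14\ \text{ and }\ c_j=-1;\\
&s_{L_j}=1,\ \ c_j=1,\ \text{ and $(c^{L_j},a_{L_j})$ is a certificate.}
\end{aligned}
\end{equation}
If $s_{L_j}<\frac14$, then \eqref{f:c} gives $c_j=-1$. Otherwise, by (R2), every entry of $w_{L_j}$ has absolute value at least $\frac18$. The first term of \eqref{f:a} then dominates, so $a_{L_j}$ is Boolean. The vector $c^{L_j}$ is Boolean by induction. Hence $(c^{L_j},a_{L_j})$ is a certificate by (R2). Now $s_{L_j}=1$ by (R1), and $c_j=1$ by \eqref{f:c}.

\paragraph{The update circuit is correct.}
By \eqref{f:g}, a gate equals $1$ if one input is $-1$, whatever the other input is, and it equals $-1$ if both inputs are $1$. By \eqref{eq:dich}, $a_{L_j}$ can be fractional only when $c_j=-1$, and then every gate that reads it equals $1$. So all gates are Boolean and the circuit is evaluated correctly. Let $a^+=o_{-p-1}$ be its output.

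The selected label $\ell$ is a vertex with $V(\ell)=\#c$. This is clear if $\#c=0$. Otherwise it follows from \eqref{eq:dich}, because $\#c^{L_j}=\#c-1$ for the least $j$ with $c_j=1$.

\paragraph{Decoding.}
Given a point within distance $\frac14$ of the equilibrium, list the zero label, the labels given by the signs of all $a_r$, and the images of these labels under $S$. By (R2), every register with $s_r>0$ is read correctly. Test all labels and pairs in the list, and suppose that none is a solution. Then $\ell$ is not a solution of type (i), so $(c,a^+)$ is a certificate.

We prove the following claim for $j=-p,\dots,d$:
\begin{quote}
$c_i=1$ for $0\le i<j$, and $o_{j-1}$ has sign vector $a^+$ and entries of absolute value at least $\frac12$.
\end{quote}
It holds for $j=-p$. Assume it for some $j<d$. Let $r=L_j$ if $j\ge0$ and $c_j=-1$, and let $r=R_j$ otherwise. In both cases $c^r=c$.

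If $s_r=0$, then $w_r=0$. If $s_r>0$, then the sign vector of $(c,a_r)$ is a certificate by (R2). It equals $(c,a^+)$, since the list has no solution of type (ii). So the data part of $w_r$ is either zero or has sign vector $a^+$. In both cases the force \eqref{f:a} has sign vector $a^+$. Hence $a_r=a^+$, and $s_r=1$ by (R1).

If $r=L_j$, this contradicts \eqref{eq:dich}. So $r=R_j$, and (R2) gives the claim for $j+1$.

For $j=d$, the claim says that $\#c=2^d-1$. This is impossible because $(c,a^+)$ is a certificate. Hence the list contains a solution. \qed

\subsection{Proof of Lemma~\ref{lem:middle}}

From \eqref{eq:par} and \eqref{eq:Y},
\begin{equation}\label{eq:DY}
\|\nabla Y_i(x)\|^2=\frac\theta{e_i}\cdot\frac1m\sum_l\omega'\Big(\frac{x_{il}}{h_i}+\phi_{il}\Big)^2\le\frac1{e_i},
\qquad\|\nabla^2Y_i(x)\|\le\frac{12\theta\mu}{e_i}.
\end{equation}
The features use disjoint blocks of variables. So for $|\lambda_i|\le4e_i$, the Hessian of $\sum_i\lambda_iY_i$ has norm at most $48\theta\mu\le\mu/4$. Hence $G_{\Phi,\lambda}=\Phi+\sum_i\lambda_iY_i$ is $\frac\mu4$-strongly convex and $3\mu$-smooth. Denote its minimizer by $X(\Phi,\lambda)$.

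\paragraph{The good event.}
Let $D=\lceil N/\eta\rceil$, and let $\Lambda$ be the set of $\lambda$ with $\lambda_i/e_i\in\frac1D\mathbb Z\cap[-4,4]$ for all $i$. Then $|\Lambda|\le(10N/\eta)^N$.

Fix $\Phi\in\cF$, an index $i$, and $\lambda'\in\Lambda$ with $\lambda'_i=0$. The point $X'=X(\Phi,\lambda')$ is independent of the phases of block $i$. Conditionally on $X'$, the terms of $Y_i(X')$ are independent. They have mean zero because $\omega(\tau+1)=-\omega(\tau)$. Also, each argument of $\omega$ lies in $[\frac14,\frac34]$ modulo $1$ with probability at least $\frac12$, and there $\omega'^2\ge5$. By Hoeffding's inequality,
\begin{equation}\label{eq:good}
|Y_i(X')|\le\tfrac12\qquad\text{and}\qquad\|\nabla Y_i(X')\|^2\ge\theta/e_i,
\end{equation}
except with probability at most $2\exp(-m\mu^2/8)+\exp(-m/8)$. By a union bound, \eqref{eq:good} holds for all choices of $(\Phi,i,\lambda')$ with probability at least \eqref{eq:prob}. Assume this event.

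\paragraph{The inequality.}
Let $\Phi,x,\lambda$ be as in the lemma. Round the entries of $\lambda$ away from zero to get $\hat\lambda\in\Lambda$. Write $G=G_{\Phi,\hat\lambda}$ and $X=X(\Phi,\hat\lambda)$. By \eqref{eq:DY},
\[
\|\nabla G(x)\|\le\eta+\sum_i\sqrt{e_i}/D\le2\eta .
\]
Strong convexity gives $\|x-X\|\le8\eta/\mu$, and so $|Y_i(x)-Y_i(X)|\le\frac12$ for all $i$.

Inequality \eqref{eq:resp} is trivial if $\lambda_i=0$, so assume $\lambda_i\ne0$. Let $X'$ minimize $G-\hat\lambda_iY_i$. Then $X'$ satisfies \eqref{eq:good}, and $\nabla G(X')=\hat\lambda_i\nabla Y_i(X')$. The minimality of $X'$ and the smoothness of $G$ give
\[
\hat\lambda_i\big(Y_i(X')-Y_i(X)\big)\ \ge\ G(X')-G(X)\ \ge\ \frac{\|\nabla G(X')\|^2}{6\mu}\ \ge\ \frac{\theta\hat\lambda_i^2}{6\mu e_i}.
\]
Divide by $|\hat\lambda_i|$, and use $|\hat\lambda_i|\ge|\lambda_i|$ and $\theta/(6\mu)\ge2/\gamma$. We get
\[
\sgn(\lambda_i)Y_i(X)\le\frac12-\frac{2|\lambda_i|}{\gamma e_i}.
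\]
Passing from $X$ to $x$ adds at most $\frac12$, which proves \eqref{eq:resp}. \qed

\subsection{Proof of Lemma~\ref{lem:outer}}

Descriptions can be combined under nonnegative sums, maxima, affine substitutions, addition of affine functions, and partial minimization over a polytope. Sizes add under these operations. Errors are multiplied by the coefficients involved, which have polynomially many bits. It therefore suffices to write $H$ in this way using polynomially many functions that have small descriptions. Since the phases lie in $[0,2]$, all ranges and accuracies can be chosen independently of them.

\paragraph{Reduction to functions of one variable.}
For $p\in[-1,1]^m$ with mean $\bar p$, and for $\zeta\in[-1,1]$, let
\[
K(p,\zeta)=3\Big|\frac{\bar p}\mu-\zeta\Big|+\frac12\Big(\frac{|\bar p|}\mu-1\Big)_+^2+\frac1{2m\mu^2}\sum_l(p_l-\bar p)^2 .
\]
Write $\omega_{il}=\omega(x_{il}/h_i+\phi_{il})$ and $\omega_i=(\omega_{il})_l$. Expanding the last sum gives
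\[
3|Y_i-z_i|-\hub(Y_i)=K(\omega_i,z_i)-\frac1{2m\mu^2}\sum_l\omega_{il}^2 .
\]
The function $K$ is $\frac6{m\mu^2}$-Lipschitz in each $p_l$. Hence
\[
K(\omega_i,z_i)=\min_{p_i\in[-1,1]^m}\Big\{K(p_i,z_i)+\frac6{m\mu^2}\sum_l|\omega_{il}-p_{il}|\Big\}.
\]
Put $\pi_\pm=\theta(\pm12\omega-\omega^2)$. Since $e_i/(m\mu^2)=\theta h_i^2$, the value $H(x)$ is the minimum over $z\in Z$ and $p\in[-1,1]^{Nm}$ of
\begin{align*}
&\tfrac12\sum_ie_iz_i^2-U(z)+\sum_ie_iK(p_i,z_i)\\
&\qquad+\sum_{i,l}\max_\pm\Big\{\tfrac12x_{il}^2+\tfrac12h_i^2\,\pi_\pm\Big(\frac{x_{il}}{h_i}+\phi_{il}\Big)\mp6\theta h_i^2p_{il}\Big\}.
\end{align*}
By diagonal dominance, the quadratic part in $z$ is a nonnegative combination of terms $z_i^2$ and $(z_i\pm z_j)^2$. The function $K$ is built from absolute values and squares, because $(\zeta)_+^2=\min\{\tau^2:\tau\ge\zeta,\ \tau\ge0\}$.

In the last sum, substitute $\tau=x_{il}/h_i+\phi_{il}+2^J$, where $J\ge1$ is polynomially bounded and large enough that $\tau\in[0,2^{J+1}]$. Each term in braces becomes an affine function plus $\frac12h_i^2F(\tau)$, where $F(\tau)=\tau^2+\pi_\pm(\tau)$. For small $\theta$, $F$ is convex. It remains to describe $\tau^2$ on $[0,1]$ and $F$ on $[0,2^{J+1}]$.

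\paragraph{Folding.}
The functions $\pi_\pm$ are symmetric about every integer $\rho>0$. We claim that, for $\tau\in[0,2\rho]$,
\begin{equation}\label{eq:fold}
F(\tau)=\min\big\{F(\tau')+2\rho(\tau-\tau'):\ 0\le\tau'\le\tau,\ \ \tau'\le2\rho-\tau\big\}.
\end{equation}
Since $F$ is convex and $F'(\rho)=2\rho$, the expression is nonincreasing in $\tau'\le\rho$. So the minimum is at $\tau'=\min\{\tau,2\rho-\tau\}$, where equality follows from the symmetry.

Thus one more variable doubles the interval of a description without increasing its error. This reduces $F$ to the interval $[0,1]$. For the function $\tau^2$, identity \eqref{eq:fold} holds for every real $\rho>0$. Starting from the approximation $0$ on $[0,2^{-j}]$, we obtain a $4^{-j}$-description of $\tau^2$ on $[0,1]$ with $O(j)$ variables.

\paragraph{The interval $[0,1]$.}
Let $\psi$ be the value function of a $\delta'$-description of $\tau^2$ on $[0,1]$. Let $\mathcal C$ be the cone generated by the points $(1,\tau,\zeta)$ with $\tau\in[0,1]$ and $\psi(\tau)\le\zeta\le1$. Homogenizing the description gives a small linear system for $\mathcal C$. The cone contains $(1,\tau,\tau^2)$ for all $\tau\in[0,1]$. Moreover, every $(\alpha_0,\alpha_1,\alpha_2)\in\mathcal C$ satisfies
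\begin{equation}\label{eq:cone}
\alpha_0\ge0,\qquad\alpha_2-2\tau_0\alpha_1+\tau_0^2\alpha_0\ge-\delta'\alpha_0\quad\text{for all real }\tau_0,
\end{equation}
because the generators do.

On $[0,1]$, $F$ is a polynomial of degree $6$. Let $B_i(\tau)=\binom4i\tau^i(1-\tau)^{4-i}$ for $0\le i\le4$. Given $\tau_0\in[0,1]$, minimize $\mathcal L(F)$ over linear functionals $\mathcal L$ on polynomials of degree at most $6$, subject to
\[
\mathcal L(1)=1,\quad\mathcal L(\tau)=\tau_0,\quad\mathcal L(\tau^j)\in[0,1],\quad
\big(\mathcal L(B_i),\mathcal L(\tau B_i),\mathcal L(\tau^2B_i)\big)\in\mathcal C
\]
for all $i$ and $j$. This is a linear program. Evaluation at $\tau_0$ is feasible, so its value is at most $F(\tau_0)$.

For the lower bound, write
\[
F(\tau)-F(\tau_0)-F'(\tau_0)(\tau-\tau_0)=(\tau-\tau_0)^2\sum_{i=0}^4b_iB_i(\tau).
\]
For $\theta=0$ all $b_i$ equal $1$, and in general $b_i=1+O(\theta)$ uniformly in $\tau_0$. So $b_i\in[0,2]$ for small $\theta$. Apply a feasible $\mathcal L$ to this identity, and use \eqref{eq:cone} and $\sum_iB_i=1$. We get $\mathcal L(F)\ge F(\tau_0)-2\delta'$. Hence the program is a $2\delta'$-description of $F$ on $[0,1]$. \qed

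\subsection{Proof of Theorem~\ref{thm:red}}

\paragraph{The family $\cF$.}
Subscripts on $Q'$ and $q'$ denote blocks. For $|\alpha-1|\le4\sigma$ and $|t|\le1$, define
\[
\Phi_{\alpha,t}(x)=\tfrac12\|x\|^2+\alpha\Big(-\tfrac{1-\mu}2\|x\|^2+\tfrac12x^\top Q'_{xx}x+\langle q'_x+tQ'_{xt},\,x\rangle\Big).
\]
Its Hessian is within $6\sigma\le\mu/2$ of $\mu I$. Let $\cF$ consist of these functions for $(\alpha,t)$ on a grid of spacing at most $\eta/10$, so that $|\cF|\le(30/\eta)^2$. The family does not depend on the phases. So the conclusion of Lemma~\ref{lem:middle} holds with probability at least $1-2^{-N}$. Assume that it does, and let $u^\circ=(x^\circ,t^\circ,v^\circ)$ be any $\eps$-KKT point.

\paragraph{Removing the linear constraints.}
Let $g^\circ$ be the gradient of the perturbed objective at $u^\circ$. The KKT conditions give $\langle g^\circ,u'-u^\circ\rangle\ge-4\eps$ for all $u'\in\cB$ with $Au'=Au^\circ$. This set is within Hausdorff distance $\kappa\eps=\delta$ of the feasible set. The gradient is bounded and Lipschitz on $\cB$, with absolute constants. Hence there is a feasible $u=(x,t,v)$ with $\|u-u^\circ\|\le\delta$ whose gradient $g=(g_x,g_t,g_v)$ satisfies
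\[
\langle g,u'-u\rangle\ge-C\delta\qquad\text{for all feasible }u'.
\]
We have $|g_t-1|\le3\sigma$, so $\alpha=1/g_t$ satisfies $|\alpha-1|\le4\sigma$. Put $J=H+\alpha\langle g_x,\cdot\rangle$. By \eqref{eq:epi} and the bound $\delta$ on the auxiliary variables,
\[
J(x')\ge J(x)-C\delta\qquad\text{for all }x'\in\cX .
\]

Let $\bar x$ minimize $J+\frac12\|\cdot-x\|^2$ over $\cX$. Then $\|\bar x-x\|\le C\sqrt\delta$. Put $y=Y(\bar x)$. Since $\Gamma$ is finite and convex and $Y$ is smooth, the subdifferential of $\Gamma\circ Y$ at $\bar x$ is $\{\sum_i\xi_i\nabla Y_i(\bar x):\xi\in\partial\Gamma(y)\}$ \cite[Theorem~10.6]{rw}. So there are $\xi\in\partial\Gamma(y)$ and $\nu\in\cN_\cX(\bar x)$ with
\[
\bar x+\alpha g_x+\sum_i\lambda_i\nabla Y_i(\bar x)+\nu=x-\bar x,\qquad\lambda_i=\xi_i-e_i\,\hub'(y_i).
\]
The vector $\bar x+\alpha g_x$ is within $C\sqrt\delta$ of $\nabla\Phi_{\alpha,t}(\bar x)$. For small $c_0$ we obtain
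\begin{equation}\label{eq:stat}
\Big\|\nabla\Phi_{\alpha,t}(\bar x)+\sum_i\lambda_i\nabla Y_i(\bar x)+\nu\Big\|\le\frac{\eta\beta}2,\qquad\|\bar x-x^\circ\|\le\eta .
\end{equation}

Let $z$ attain the minimum in \eqref{eq:Gamma} at $y$. A subgradient of an attained infimal convolution is a subgradient of both parts. Therefore
\begin{equation}\label{eq:xi}
\xi\in(e_iz_i)_i-\nabla U(z)+\cN_Z(z),\qquad\xi_i\in3e_i\,\partial|\cdot|(y_i-z_i).
\end{equation}
In particular, $|\lambda_i|\le4e_i$.

\paragraph{The bounds on $x$ are inactive.}
Suppose $\bar x_{il}=\beta$, and consider entry $(i,l)$ of the vector in \eqref{eq:stat}. The first term contributes at least $\mu\beta/2-4\sigma$. The second has absolute value at most $12e_i/(\mu mh_i)=12\theta\mu h_i\le\mu\beta/10$. The third is nonnegative. The total exceeds $\mu\beta/3>\eta\beta/2$, a contradiction. The case $\bar x_{il}=-\beta$ is symmetric. Hence $\nu=0$.

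\paragraph{The features form an equilibrium.}
Rounding $(\alpha,t)$ to the grid changes $\nabla\Phi_{\alpha,t}(\bar x)$ by at most $3\eta/10$. So Lemma~\ref{lem:middle} applies to $(\bar x,\lambda)$ and gives \eqref{eq:resp}.

If $y_i>z_i$, then \eqref{eq:xi} gives $\xi_i=3e_i$, and so $\lambda_i\ge2e_i$. Now \eqref{eq:resp} gives $y_i\le1-4/\gamma<-1\le z_i$, a contradiction. The case $y_i<z_i$ is symmetric. Hence $y=z$.

It follows that $|y_i|\le1$, so \eqref{eq:resp} gives $|\lambda_i|\le\gamma e_i$. It also follows that $\lambda_i=\xi_i-e_iz_i$, so \eqref{eq:xi} gives $\nabla U(z)+\lambda\in\cN_Z(z)$. Thus $z$ is a $\gamma$-equilibrium.

Finally, \eqref{eq:DY} and \eqref{eq:stat} give $|Y_i(x^\circ)-z_i|\le\eta/\sqrt{e_i}\le\frac14$ for all $i$. Applying Lemma~\ref{lem:inner} to $Y(x^\circ)$ yields a solution of \textsc{Line}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Given an instance of \textsc{Line}, draw the phases and build \eqref{eq:hard}. Its matrix $Q$ is diagonal and negative semidefinite, and its dimension $n$ does not depend on the phases. Independently draw the noise of Definition~\ref{def:sm} with $s=\sigma/(10n)$. Then
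\[
\mathbb E\big(\|q'\|^2+\|Q'\|_F^2\big)=(n+n^2)s^2\le\sigma^2/50 .
\]
By Markov's inequality, the hypothesis of Theorem~\ref{thm:red} holds with probability at least $49/50$.

Run the smoothed algorithm with tolerance $\eps$, and stop it at its time bound. The size of \eqref{eq:hard}, $1/s$ and $\log(1/\eps)$ are polynomially bounded, so this takes polynomial time. The algorithm reads polynomially many bits of the noise, and these can be sampled in polynomial time with total variation error at most $1/100$.

By Theorem~\ref{thm:red}, the output yields a solution of \textsc{Line} with probability at least
\[
\tfrac23-\tfrac1{50}-\tfrac1{100}-2^{-N}>\tfrac12,
\]
since $N\ge3$. Solutions can be checked in polynomial time, so repetition makes the failure probability exponentially small. As \textsc{Line} is UEOPL-complete, the theorem follows. \qed

\end{document}
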